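\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmn}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{asm}{Assumption}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem*}{Remark}

\def\G{\Gamma}
\def\g{\gamma}
\def\La{\Lambda}
\def\ka{\kappa}
\def\ve{\varepsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\tb{{\bar\theta}}
\def\tmod{{\tau_{\mathrm{mod}}}}
\def\smod{{\sigma_{\mathrm{mod}}}}
\def\Ft{\mathrm{Flag}(\tmod)}
\def\hd{\dim_{\mathrm{Haus}}}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\dist}{dist}
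\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}

\title{Horospheres of Anosov subgroups\\ and the boundary of the limit cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine what becomes of Hedlund's minimality theorem for Zariski dense Anosov subgroups of semisimple Lie groups. Up to a uniformly bounded translation, the orbit closure of a horosphere based at a limit point is cut out by linear inequalities, indexed by a face of the dual limit cone. We characterize the dense orbits and compute the Hausdorff dimension of the base of every orbit closure. As soon as the limit cone has dimension at least two, non-dense orbits always exist and minimal sets never do. The main tool is an orbital counting estimate which is uniform on the closed limit cone. It shows that the Cartan projection of an Anosov subgroup is at finite Hausdorff distance from its limit cone.
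\end{abstract}

A horosphere in the hyperbolic space $\mathbb H^n$ is specified by an ideal point and a real number, the value of a Busemann function. The action of a discrete group of isometries on the space of horospheres is closely tied to its Patterson--Sullivan theory, since every conformal density defines an invariant measure on that space. The basic topological result about this action goes back to Hedlund's work on Fuchsian groups:

\begin{thmn}[Hedlund \cite{He}; see Dal'Bo \cite{Dal}]
A nonelementary convex-cocompact group of isometries of $\mathbb H^n$ acts minimally on the space of horospheres based at its limit points.
\end{thmn}

For lattices in semisimple Lie groups, the orbit closures of horospheres were found by Veech \cite{Ve} and Dani \cite{Dani}. For Anosov subgroups, the higher rank counterparts of convex-cocompact groups, the measure-theoretic half of the picture is now complete. Dey--Kapovich \cite{DK} proved uniqueness and ergodicity of the conformal densities attached to Finsler metrics, and identified the Finsler critical exponent with the Hausdorff dimension of the limit set. Lee--Oh \cite{LeO} proved, for the full flag manifold, that the associated measures on the space of horospheres are ergodic. Recently, Choi--Kim \cite{ChK} showed that there are no other ergodic Radon measures over the limit set.

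Much less is known about the topological half. Conze--Guivarc'h \cite{CG} asserted that minimality persists for Zariski dense Schottky groups in $\mathrm{SL}(d,\R)$. Landesberg--Oh \cite{LaO} pointed out a gap in the argument. They proved that dense orbits correspond to \emph{horospherical} limit points, and produced a non-dense orbit whenever a Jordan projection lies on the boundary of the limit cone. This leaves open what the non-dense closures are, and whether they exist for every Anosov subgroup. The difficulty is that such orbits are governed by the boundary of the limit cone, while Patterson--Sullivan measures only see its interior.

In this paper we answer both questions, by extending orbital counting to the boundary of the cone.

\subsection*{Main results}

Let $X=G/K$ be a symmetric space of noncompact type with base point $x_0$, and let $\tmod$ be an $\iota$-invariant face of the model chamber $\smod$. Let $V$ be the linear span of $\tmod$ and $r=\dim V$. For $\tmod=\smod$, the number $r$ is the rank of $X$. We write $\ka(g)\in V$ for the orthogonal projection to $V$ of the Cartan projection of $g$, and $\beta(g,\tau)\in V$ for the Busemann cocycle (see Section \ref{sec:prelim}).

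Let $\G<G$ be a nonelementary $\tmod$-Anosov subgroup with flag limit set $\La\subset\Ft$. Its \emph{limit cone} $\cL\subset V$ consists of all limits of $\ka(\g_n)/t_n$ with $\g_n\in\G$ and $t_n\to\infty$. The \emph{dual cone} $\cL^*$ consists of the linear forms on $V$ which are nonnegative on $\cL$. The space of horospheres based at limit points is
\[
\cH=\La\times V,\qquad \g(\tau,v)=(\g\tau,\ v+\beta(\g,\tau)).
\]
The translations $(\tau,v)+w=(\tau,v+w)$ commute with $\G$. For $\phi\in V^*$ and $x=(\tau,v)\in\cH$, define the \emph{height}
\[
h_\phi(x)=\inf_{\g\in\G}\phi\big(v+\beta(\g,\tau)\big)\in[-\infty,\infty),
\]
and put
\[
E(\tau)=\{\phi\in V^*\mid h_\phi(x)>-\infty\},\qquad
Z(x)=\{y\in\cH\mid h_\phi(y)\ge h_\phi(x)\text{ for all }\phi\in V^*\}.
\]
The heights are the evident obstructions to reaching $y$ from $x$. Our first theorem says that, up to a bounded error, there are no others. Hausdorff dimensions refer to the Gromov premetric of \cite{DK} for a fixed $\iota$-invariant type $\tb\in\inte(\tmod)$, and $\psi$ is Quint's growth indicator (Definition \ref{def:psi}).

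\begin{mainthm}\label{A}
Let $\G$ be a Zariski dense $\tmod$-Anosov subgroup. There is a constant $C$ such that, for every $x=(\tau,v)\in\cH$,
\[
\overline{\G x}\ \subset\ Z(x)\ \subset\ \overline{\G x}+B(0,C).
\]
Moreover,
\begin{enumerate}[(i)]
\setlength\itemsep{0em}
\item For every $\ve>0$ there is $e\in V$, independent of $x$, such that $Z(x)+e\subset\overline{\G x}+B(0,\ve)$.
\item The set $E=E(\tau)$ is a proper face of $\cL^*$. The projection of $\overline{\G x}$ to $\La$ equals
$\La_E=\{\tau'\in\La\mid E(\tau')\supset E\}$.
Each fiber of $Z(x)$ over $\La_E$ lies between two translates of the cone $E^*=\{w\in V\mid \phi(w)\ge0\text{ for all }\phi\in E\}$.
\item The orbit $\G x$ is dense in $\cH$ if and only if $E(\tau)=\{0\}$.
\item If $r\ge2$, then every maximal proper face of $\cL^*$ equals $E(\tau)$ for some $\tau$. In particular, there are non-dense orbits. Furthermore, $\cH$ contains no minimal closed invariant subset.
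\item For $E=E(\tau)$,
\[
\hd\La_E=\max\{\psi(u)\mid u\in\cL,\ \langle u|\tb\rangle=1,\ \phi(u)=0\text{ for all }\phi\in E\}.
\]
If $r\ge2$, the base points of non-dense orbits form a set of Hausdorff dimension $\max\{\psi(u)\mid u\in\partial\cL,\ \langle u|\tb\rangle=1\}$.
\end{enumerate}
\end{mainthm}

When $r=1$, the only proper face of $\cL^*$ is $\{0\}$, and (iii) is the classical minimality theorem. When $E=\{0\}$, the maximum in (v) is the Finsler critical exponent, and (v) is the dimension formula of \cite[Thm. A]{DK}.

The two inclusions are proven in Theorem \ref{thm:closure}, which does not require Zariski density. Part (i) is Theorem \ref{thm:fine}. Part (ii) follows from Corollaries \ref{cor:face} and \ref{cor:base}, part (iii) is Theorem \ref{thm:dense}, part (iv) is Corollary \ref{cor:minimal}, and part (v) follows from Theorem \ref{thm:hd}.

\begin{rem*}
For $\tmod=\smod$, let $P=MAN$ be a minimal parabolic subgroup. Closed $\G$-invariant subsets of $\cH$ correspond to closed $MN$-invariant subsets of $\{[g]\in\G\backslash G\mid gP\in\La\}$, so Theorem \ref{A} describes the closures of horospherical orbits there. By the main theorem of \cite{LaO}, part (iii) also decides which $N$-orbits are dense in their $P^\circ$-minimal sets.
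\end{rem*}

Theorem \ref{A} rests on a counting estimate, which holds for all Anosov subgroups. Let
\[
N(v,R)=\card\{\g\in\G\mid \|\ka(\g)-v\|\le R\}.
\]

\begin{mainthm}\label{B}
Let $\G$ be a nonelementary $\tmod$-Anosov subgroup. There are constants $C$ and $R_0$ such that, for all $v\in V$ and $R\ge0$:
\begin{enumerate}[(i)]
\setlength\itemsep{0em}
\item $N(v,R_0)\ge C^{-1}(1+\|v\|)^{1-r}\,e^{\psi(v)}$ (Theorem \ref{thm:count}).
\item $N(v,R)\le C(1+R)\max\{e^{\psi(w)}\mid \|w-v\|\le R+R_0\}$ (Theorem \ref{thm:count}).
\item The Hausdorff distance between $\ka(\G)$ and $\cL$ is at most $R_0$ (Corollary \ref{cor:bounded}).
\end{enumerate}
If, in addition, $\tmod=\smod$, then
\begin{enumerate}[(i)]
\setcounter{enumi}{3}
\item every proper action of $\G$ on a reductive homogeneous space $G/H$ is sharp (Corollary \ref{cor:sharp}).
\end{enumerate}
\end{mainthm}

We do not determine a non-dense closure below the scale $C$, except through Theorem \ref{A}(i). In the related setting of $\Z$-covers of hyperbolic surfaces, this finer structure is known to depend delicately on the metric \cite{FLM1,FLM2}. We also make no claim about horospheres based outside the limit set.

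\medskip\noindent
{\bf Some historical remarks.}
The limit cone is due to Benoist \cite{B97}, who proved for Zariski dense groups that it is convex and that $\ka(\G)$ stays within bounded distance of it. The new half of Theorem \ref{B}(iii) is the opposite inclusion. Convergence of rescaled Cartan projections, that is, the same statement with a sublinear error, appears in the work of Breuillard--Sert \cite{BS} and Cantrell--Reyes--Sert \cite{CRS}. The growth indicator was introduced by Quint \cite{Q1}. In a fixed interior direction, the thermodynamic formalism gives exact asymptotics, which are sharper than Theorem \ref{B}(i); see Sambarino \cite{Sa} and Chow--Oh \cite{CO}. These asymptotics are not uniform near $\partial\cL$. Boundary values of $\psi$ were recently computed by Canary--Kim \cite{CaK} for pairs of Fuchsian representations.

Several ideas in our proofs come from elsewhere. Halving a path by the Borsuk--Ulam theorem is the argument of Hobby--Rice \cite{HR} and Alon--West \cite{AW}. Burago \cite{Bu} used it to show that a periodic metric is at bounded distance from its stable norm. We apply it to geodesic words and keep track of the multiplicity of the operation, which is what produces the growth indicator. The heights $h_\phi$ are vector-valued relatives of the \emph{slack} of Farre--Landesberg--Minsky \cite{FLM1,FLM2}, and the easy inclusion $\overline{\G x}\subset Z(x)$ has an analogue in their work. The use of Jordan projections in Section \ref{sec:dense} follows \cite{Dal,LaO}. The lower bound in Section \ref{sec:hd} adapts Furstenberg's argument for subshifts \cite[Prop. III.1]{Fu}.

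\section*{Notations}
\begin{itemize}
\setlength\itemsep{0em}
\item $B(v,R)$: Closed ball in $V$
\item $|\g|$, $(\cdot|\cdot)$: Word length and Gromov product based at $1\in\G$
\item $\ell(\g)=\langle\ka(\g)|\tb\rangle$: Finsler distance from $x_0$ to $\g x_0$
\item $g*z$: Concatenation (see Subsec. \ref{sec:concat})
\item $O(t)$: A number or vector of norm at most $Ct$, where $C$ depends only on $\G$, its generating set, $x_0$ and $\tb$
\end{itemize}

\section{Geometric preliminaries}\label{sec:prelim}

We use the terminology of \cite[Sec. 1]{DK}, and recall only what the proofs require.

\begin{asm}
The group $G$ is a connected semisimple real algebraic group without compact factors.
\end{asm}

\subsection{Vector-valued distances and Busemann cocycles}

Let $d_\Delta$ be the distance on $X$ with values in the Weyl chamber $\Delta$. Then $\ka(g)$ is the orthogonal projection of $d_\Delta(x_0,gx_0)$ to $V$. The triangle inequality for $d_\Delta$ gives
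\begin{equation}\label{eq:lip}
\|\ka(agb)-\ka(g)\|\le d_{\mathrm{Riem}}(x_0,ax_0)+d_{\mathrm{Riem}}(x_0,bx_0).
\end{equation}
The \emph{Busemann cocycle} is the continuous map $\beta:G\times\Ft\to V$ given by
\begin{equation}\label{eq:beta}
\beta(g,\tau)=\lim_{n\to\infty}\big(\ka(gg_n)-\ka(g_n)\big),
\end{equation}
where $(g_nx_0)$ is any sequence flag-converging to $\tau$; see \cite[Prop. 5.43]{KL}. It satisfies
\[
\beta(gh,\tau)=\beta(g,h\tau)+\beta(h,\tau).
\]

Both maps have a standard linear description (see \cite{Q2} or \cite[Ch. 6]{BQ}). There are a basis $\chi_1,\dots,\chi_r$ of $V^*$, representations of $G$ on euclidean spaces $W_1,\dots,W_r$, and continuous equivariant maps $l_i:\Ft\to\mathbb P(W_i)$ such that
\begin{equation}\label{eq:linear}
\chi_i(\ka(g))=\log\|g\|_{W_i},\qquad \chi_i(\beta(g,\tau))=\log\|gw\|\quad\text{for a unit vector }w\in l_i(\tau).
\end{equation}

\begin{lem}\label{lem:equi}
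Given $\tau\in\Ft$ and $L,\ve>0$, there is a neighborhood $U$ of $\tau$ with the following property. If $g\in G$ and $\|\beta(g,\tau)-\ka(g)\|\le L$, then $\|\beta(g,\tau')-\beta(g,\tau)\|\le\ve$ for all $\tau'\in U$.
\end{lem}

\begin{proof}
Let $w\in l_i(\tau)$ and $w'\in l_i(\tau')$ be unit vectors. By \eqref{eq:linear}, $\|gw\|\ge c\|g\|$, where $c>0$ does not depend on $g$. Hence $\|gw'\|/\|gw\|$ differs from $1$ by at most $c^{-1}\|w-w'\|$.
\end{proof}

\subsection{Anosov subgroups}

\begin{asm}
The subgroup $\G<G$ is nonelementary and $\tmod$-Anosov.
\end{asm}

We use the characterization of Kapovich--Leeb--Porti \cite{KLP}; see also \cite[Secs. 1 and 4]{DK}. The group $\G$ is word hyperbolic. Its Gromov boundary is equivariantly identified with $\La$, and if $\g_n\to\tau$ in $\G\cup\La$, then $\g_nx_0$ flag-converges to $\tau$. The orbit map sends each sufficiently long word geodesic uniformly close to the $\tmod$-diamond spanned by the images of its endpoints. Finally, for some $C\ge1$,
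\begin{equation}\label{eq:qi}
C^{-1}|\g|-C\le\ell(\g)\le\|\ka(\g)\|\le C|\g|.
\end{equation}
Thus $\langle u|\tb\rangle>0$ for every nonzero $u\in\cL$. We also have $\ell(\g^{-1})=\ell(\g)\ge0$.

We extend the Gromov product to $\G\cup\La$ in the usual way, and fix $\delta$ such that
\begin{equation}\label{eq:hyp}
(z|z'')\ge\min\{(z|z'),(z'|z'')\}-\delta,\qquad (g|gz)\ge|g|-(g^{-1}|z)-\delta
\end{equation}
for all $g\in\G$ and $z,z',z''\in\G\cup\La$. A \emph{ray to} $\tau\in\La$ is a word geodesic $(\g_n)_{n\ge0}$ with $\g_0=1$ and $\g_n\to\tau$.

\begin{lem}[Coarse additivity]\label{lem:add}
Suppose that $g\in\G$, $z\in\G\cup\La$ and $(g^{-1}|z)\le L$. Then
\[
\ka(gz)=\ka(g)+\ka(z)+O(1+L)\ \text{ if }z\in\G,\qquad
\beta(g,z)=\ka(g)+O(1+L)\ \text{ if }z\in\La.
\]
\end{lem}

\begin{proof}
Let $z\in\G$. The point $g$ lies within distance $L+O(1)$ of a word geodesic from $1$ to $gz$. If $|gz|$ is bounded, the claim follows from \eqref{eq:lip}. Otherwise, $gx_0$ lies within distance $O(1+L)$ of a point $y$ of the diamond spanned by $x_0$ and $gzx_0$. For every type in $\inte(\tmod)$, the point $y$ is on a Finsler geodesic of that type from $x_0$ to $gzx_0$ \cite[Subsec. 5.1.3]{KL}. These types span $V$, so the first claim follows from the triangle inequality for $d_\Delta$. The second follows from the first and \eqref{eq:beta}.
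\end{proof}

An element $b\in\G$ of infinite order has an attracting fixed point $b^+\in\La$. The vector $\lambda(b)=\lim\ka(b^n)/n\in\cL$ is the projection to $V$ of its Jordan projection. Taking $g_n=b^n$ in \eqref{eq:beta} and averaging gives
\begin{equation}\label{eq:jordan}
\beta(b,b^+)=\lambda(b).
\end{equation}
Zariski density enters only through the next theorem. It is due to Benoist \cite{B97,B00}, and is recorded for $\tmod=\smod$ in \cite[Sec. 3]{LaO}, where $\G$ may be any Zariski dense discrete subgroup. The general case follows because the projection to $V$ is an open map.

\begin{thm}[Benoist]\label{thm:benoist}
If $\G$ is Zariski dense, then $\cL$ has nonempty interior, and the vectors $\lambda(b)$ which lie in $\inte\cL$ generate a dense subgroup of $V$.
\end{thm}

\subsection{Concatenation}\label{sec:concat}

The following fact about hyperbolic groups is well known.

\begin{lem}\label{lem:connector}
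There are a finite set $F\subset\G$ and a constant $L_0$ such that, for all $g\in\G$ and $z\in\G\cup\La$, some $f\in F$ satisfies $(g^{-1}|fz)\le L_0$.
\end{lem}

\begin{proof}
Take three elements of infinite order with six distinct fixed points. For some $k$, their sufficiently large powers $f_1,f_2,f_3$ satisfy $(f_i|f_j)\le k$ and $(f_i^{-1}|f_j^{-1})\le k$ for $i\ne j$, as well as $|f_i|>2k+4\delta$. By \eqref{eq:hyp}, at most one index has $(g^{-1}|f_i)>k+\delta$, and at most one has $(f_i^{-1}|z)>k+\delta$. Let $f$ correspond to a remaining index. Then $(f|fz)>k+2\delta$, and
\[
k+\delta\ge(g^{-1}|f)\ge\min\{(g^{-1}|fz),(fz|f)\}-\delta
\]
forces $(g^{-1}|fz)\le k+2\delta$.
\end{proof}

For each pair $(g,z)$ we fix such an $f$, called its \emph{connector}, and write $g*z=gfz$. By Lemma \ref{lem:add} and \eqref{eq:hyp},
\begin{align}
\ka(g*z)&=\ka(g)+\ka(z)+O(1) &&(z\in\G),\label{eq:star}\\
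\beta(gf,z)&=\ka(g)+O(1) &&(z\in\La),\label{eq:starbeta}\\
(g\,|\,g*z)&\ge|g|-O(1) &&(z\in\G\cup\La).\label{eq:starshadow}
\end{align}

\begin{lem}\label{lem:fibers}
Fix $\g\in\G$ and consider the pairs $(g,h)\in\G^2$ with $g*h=\g$.
\begin{enumerate}[(i)]
\setlength\itemsep{0em}
\item The number of pairs with a prescribed value of $|g|$ is $O(1)$.
\item The number of pairs with $\ka(g)$ in a prescribed ball of radius $R$ is $O(1+R)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a geodesic from $1$ to $\g$. The element $g$ is within distance $O(1)$ of one of its vertices $p$, and $g$ determines $h$ up to the choice of $f\in F$. So it suffices to count the possible vertices. In case (i), $|p|=|g|+O(1)$. In case (ii), two such vertices $p,p'$ with $|p|\le|p'|$ satisfy $\ka(p^{-1}p')=O(1+R)$ by Lemma \ref{lem:add}. By \eqref{eq:qi}, their distance is $O(1+R)$.
\end{proof}

\section{Growth indicator}\label{sec:growth}

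\begin{defn}[Growth indicator]\label{def:psi}
For $v\in V$, let
\[
\psi(v)=\lim_{\ve\to0}\ \limsup_{t\to\infty}\frac1t\log N(tv,t\ve).
\]
\end{defn}

This is Quint's definition \cite{Q1}, with balls in place of shells in narrow cones. The function $\psi$ is positively homogeneous and upper semicontinuous. It is finite and nonnegative on $\cL$, and equals $-\infty$ elsewhere. If $Q\subset V$ is compact and $a>\max_Q\psi$, then covering $Q$ by finitely many small balls gives a neighborhood $Q'$ of $Q$ such that
\begin{equation}\label{eq:cover}
\card\{\g\in\G\mid\ka(\g)\in tQ'\}\le e^{at}\quad\text{for all large }t.
\end{equation}

By definition, $\psi(v)$ only records what happens far out along the ray through $v$, in balls of linearly growing radius. The main result of this section is that it controls the count in a ball of fixed radius around $v$ itself.

\begin{thm}[Uniform counting]\label{thm:count}
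There are constants $C,R_0$ such that, for all $v\in V$ and $R\ge0$,
\begin{align}
N(v,R_0)&\ge C^{-1}(1+\|v\|)^{1-r}e^{\psi(v)},\label{eq:lower}\\
N(v,R)&\le C(1+R)\max\{e^{\psi(w)}\mid w\in B(v,R+R_0)\}.\label{eq:upper}
\end{align}
\end{thm}

We first record the consequence which will be used most often.

\begin{cor}\label{cor:bounded}
The Hausdorff distance between $\ka(\G)$ and $\cL$ is at most $R_0$, and $\cL$ is convex.
\end{cor}

\begin{proof}
If $v\in\cL$, then $N(v,R_0)>0$ by \eqref{eq:lower}. If $v\in\ka(\G)$, then $N(v,0)>0$, so $B(v,R_0)$ meets $\cL$ by \eqref{eq:upper}. For $v,w\in\cL$ and $t>0$, it now follows from \eqref{eq:star} that $t(v+w)$ is within distance $O(1)$ of $\ka(\G)$. Hence $v+w\in\cL$.
\end{proof}

The theorem follows from two inequalities which go in opposite directions.

\begin{lem}[Gluing]\label{lem:glue}
There is $c\ge1$ such that, for all $v\in V$, $R\ge0$ and integers $n\ge1$,
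\[
N\big(nv,\,n(R+c)\big)\ge\left(\frac{N(v,R)}{c(1+R)}\right)^n.
\]
\end{lem}

\begin{proof}
Send a tuple $(g_1,\dots,g_n)$ with $\ka(g_i)\in B(v,R)$ to $\g=g_1*(g_2*(\cdots*g_n))$. For $c$ large, \eqref{eq:star} gives $\ka(\g)\in B(nv,n(R+c))$. By Lemma \ref{lem:fibers}(ii), applied $n-1$ times, each $\g$ comes from at most $(c(1+R))^{n-1}$ tuples.
\end{proof}

\begin{lem}[Splitting]\label{lem:split}
There is $c\ge1$ such that, for all $v\in V$ and $R\ge0$,
\[
N(v,R)\le c\,(1+\|v\|+R)^{r-1}\,N\Big(\frac v2,\frac R2+c\Big)^2.
\]
\end{lem}

\begin{proof}
Let $\ka(\g)\in B(v,R)$, so that $n=|\g|$ is $O(1+\|v\|+R)$. We associate with $\g$ a pair $(\g',\g'')$ such that
\begin{equation}\label{eq:halves}
\ka(\g')=\tfrac12\ka(\g)+O(1),\qquad\ka(\g'')=\tfrac12\ka(\g)+O(1).
\end{equation}
The finitely many $\g$ with $\ka(\g)=0$ are sent to $(1,1)$. Suppose that $\ka(\g)\ne0$.

Choose a geodesic $1=\g_0,\dots,\g_n=\g$, and let $p:[0,n]\to V$ be the piecewise linear path with $p(j)=\ka(\g_j)$. By \eqref{eq:lip}, it is uniformly Lipschitz. For a point $s=(s_1,\dots,s_{r+1})$ of the unit sphere $S^r$, put $t_0=0$, $t_i=n(s_1^2+\dots+s_i^2)$, and
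\[
\Psi(s)=\sum_{i=1}^{r+1}\operatorname{sign}(s_i)\,\big(p(t_i)-p(t_{i-1})\big)\in V.
\]
The map $\Psi$ is odd. It is continuous, because the $i$-th increment tends to zero with $s_i$. By the Borsuk--Ulam theorem, $\Psi(s)=0$ for some $s$. Let $I'=\{i\mid s_i>0\}$ and let $I''$ be its complement. The increments $p(t_i)-p(t_{i-1})$ add up to $\ka(\g)/2$ over each of these sets. In particular, both sets are nonempty.

Put $g_i=\g_{\lfloor t_{i-1}\rfloor}^{-1}\g_{\lfloor t_i\rfloor}$. Then $\g=g_1\cdots g_{r+1}$ and, by Lemma \ref{lem:add},
\[
\ka(g_i)=p(t_i)-p(t_{i-1})+O(1).
\]
If $I'=\{i_1<\dots<i_k\}$, let $\g'=g_{i_1}*(g_{i_2}*(\cdots*g_{i_k}))$. Define $\g''$ from $I''$ in the same way. Now \eqref{eq:halves} follows from \eqref{eq:star}.

It remains to count the elements $\g$ which give the same pair. There are at most $2^{r+1}$ choices for $I'$. By Lemma \ref{lem:fibers}(i), the elements $g_i$, $i\in I'$, are determined up to $O(1)$ choices by $\g'$ and the lengths of all but the last of them. The same holds for $I''$. Altogether we must specify $(r+1)-2=r-1$ lengths, each of which is $O(1+\|v\|+R)$. The lemma follows.
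\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Take $c$ large enough for both lemmata, and let $R_0=2c+1$. The bound \eqref{eq:upper} follows from Lemma \ref{lem:glue} and \eqref{eq:cover} with $Q=B(v,R+c)$, by taking $n$-th roots.

For \eqref{eq:lower}, we may assume that $v\in\cL$. We first claim that
\begin{equation}\label{eq:liminf}
\liminf_{T\to\infty}\frac1T\log N(Tv,T)\ge\psi(v).
\end{equation}
Fix $t\ge3c$ and let $n=\lfloor T/t\rfloor$. For large $T$, the ball $B(ntv,n(t/3+c))$ is contained in $B(Tv,T)$. By Lemma \ref{lem:glue}, the left side of \eqref{eq:liminf} is therefore at least
\[
\frac1t\log\frac{N(tv,t/3)}{c(1+t/3)}.
\]
The upper limit of this quantity as $t\to\infty$ is at least $\psi(v)$, which proves the claim.

Now let $a_j=\log N(2^jv,2^j+2c)$. By Lemma \ref{lem:split}, there is a constant $c'$, independent of $v$, such that
\[
a_j\le2a_{j-1}+(r-1)\log(1+\|v\|)+c'j,\qquad j\ge1.
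\]
Dividing by $2^j$ and iterating, we get
\[
2^{-k}a_k\le a_0+(r-1)\log(1+\|v\|)+2c'.
\]
By \eqref{eq:liminf}, the lower limit of the left side is at least $\psi(v)$. Since $a_0=\log N(v,R_0)$, this proves \eqref{eq:lower}.
\end{proof}

\section{Heights of horospheres}\label{sec:heights}

The height $h_\phi$ is $\G$-invariant. It is upper semicontinuous, being an infimum of continuous functions. In this section we read it off from a ray.

Call $g$ a \emph{subword} of $\g$ if $\g=agb$ with $|\g|=|a|+|g|+|b|$. By Corollary \ref{cor:bounded}, a form $\phi\in\cL^*$ is at least $-R_0\|\phi\|$ on $\ka(\G)$. Together with Lemma \ref{lem:add}, this gives a constant $C_0$ such that
\begin{equation}\label{eq:subword}
\phi(\ka(g))\le\phi(\ka(\g))+C_0\|\phi\|\qquad\text{if $\phi\in\cL^*$ and $g$ is a subword of $\g$.}
\end{equation}
If $(\g_n)$ is a ray to $\tau$, then \eqref{eq:beta} and Lemma \ref{lem:add} give
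\begin{equation}\label{eq:back}
\beta(\g_n^{-1},\tau)=-\ka(\g_n)+O(1).
\end{equation}

\begin{prop}\label{prop:height}
If $\phi\notin\cL^*$, then $h_\phi\equiv-\infty$. If $\phi\in\cL^*$ and $(\g_n)$ is any ray to $\tau$, then
\[
h_\phi(\tau,v)=\phi(v)-\sup_n\phi(\ka(\g_n))+O(\|\phi\|),
\]
where both sides may be $-\infty$.
\end{prop}

\begin{proof}
A form $\phi\notin\cL^*$ is unbounded below on $\ka(\G)$, so the first claim follows from \eqref{eq:starbeta}. Let $\phi\in\cL^*$. The upper bound for $h_\phi$ follows from \eqref{eq:back}. For the lower bound, note that for every $\g\in\G$,
\[
\phi(\beta(\g,\tau))=\lim_{n\to\infty}\big(\phi(\ka(\g\g_n))-\phi(\ka(\g_n))\big)\ge-R_0\|\phi\|-\sup_n\phi(\ka(\g_n)).\qedhere
\]
\end{proof}

A \emph{face} of $\cL^*$ is a convex subcone $E$ such that $\phi_1,\phi_2\in\cL^*$ and $\phi_1+\phi_2\in E$ imply $\phi_1,\phi_2\in E$. A face which contains a relative interior point of another face contains all of that face.

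\begin{cor}\label{cor:face}
The set $E(\tau)$ consists of the forms $\phi\in\cL^*$ for which $\phi(\ka(\g_n))$ is bounded along a ray to $\tau$. It is a proper face of $\cL^*$. There is a constant $M_\tau$ such that $|h_\phi(\tau,0)|\le M_\tau\|\phi\|$ for all $\phi\in E(\tau)$.
\end{cor}

\begin{proof}
Forms in $\cL^*$ are bounded below on $\ka(\G)$. This and Proposition \ref{prop:height} give the first claim and the face property. By \eqref{eq:qi}, the form $\langle\cdot|\tb\rangle\in\cL^*$ is not in $E(\tau)$. The functionals $\phi\mapsto\phi(\ka(\g_n))$ are pointwise bounded on the finite-dimensional span of $E(\tau)$. Hence they are uniformly bounded there, which gives $M_\tau$.
\end{proof}

The next lemma produces limit points with a prescribed finite height. For a nonzero $u\in\cL$, let $W_u$ be the set of all subwords of the elements $\g$ with $\dist(\ka(\g),\R_{\ge0}u)\le R_0$. Let $\partial W_u\subset\La$ be the set of accumulation points of $W_u$.

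\begin{lem}\label{lem:exist}
The compact set $\partial W_u$ is nonempty. If $\phi\in\cL^*$ and $\phi(u)=0$, then $\phi\in E(\tau)$ for every $\tau\in\partial W_u$.
\end{lem}

\begin{proof}
By Corollary \ref{cor:bounded}, $W_u$ is infinite. By \eqref{eq:subword}, $\phi\circ\ka$ is bounded on $W_u$. Suppose that $g_k\in W_u$ converge to $\tau$. Geodesics from $1$ to $g_k$ subconverge to a ray to $\tau$. This ray lies in $W_u$, since $W_u$ is closed under taking subwords. Now apply Corollary \ref{cor:face}.
\end{proof}

\section{Orbit closures}\label{sec:closure}

\begin{thm}\label{thm:closure}
There is a constant $C$ such that $\overline{\G x}\subset Z(x)\subset\overline{\G x}+B(0,C)$ for every $x\in\cH$.
\end{thm}

The error is a translation along the fibers of $\cH\to\La$. It therefore disappears on projecting to $\La$.

\begin{cor}\label{cor:base}
Suppose that $\G$ is Zariski dense. Let $x=(\tau,v)$ and $E=E(\tau)$. Then $\overline{\G x}$ projects onto $\La_E$, and each fiber of $Z(x)$ over $\La_E$ lies between two translates of $E^*$.
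\end{cor}

\begin{proof}
By the theorem, $\overline{\G x}$ and $Z(x)$ have the same projection, which is clearly contained in $\La_E$. The fiber of $Z(x)$ over $\tau'\in\La_E$ is
\[
\{w\in V\mid\phi(w)\ge h_\phi(x)-h_\phi(\tau',0)\text{ for all }\phi\in E\}.
\]
By Corollary \ref{cor:face}, there is $M$ such that $|h_\phi(x)-h_\phi(\tau',0)|\le M\|\phi\|$ on $E$. Choose $e$ with $B(e,M)\subset\cL$. Then $\phi(e)\ge M\|\phi\|$ on $\cL^*$. So the fiber contains $e+E^*$ and is contained in $-e+E^*$.
\end{proof}

To move $x$ close to a point $y\in Z(x)$, we pull $x$ back along its own ray and push it forward along the ray of $y$. In between, we insert an element which makes up the difference of the Cartan projections. The heights guarantee that the required vector is close to $\cL$, and Corollary \ref{cor:bounded} then provides the element.

\begin{lem}\label{lem:approach}
There is a constant $R_1$ with the following property. If $x=(\tau,v)$ and $y=(\tau',v')\in Z(x)$, then there are sequences $(g_m)$ and $(k_m)$ in $\G$ such that $g_m\to\tau'$ and
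\[
\|v+\beta(k_m,\tau)+\ka(g_m)-v'\|\le R_1.
\]
\end{lem}

\begin{proof}
Let $(\g_n)$ and $(\g'_m)$ be rays to $\tau$ and $\tau'$. Fix $m$, and put
\[
z_n=v'-v-\ka(\g'_m)+\ka(\g_n).
\]
Let $\phi\in\cL^*$ be a unit form. By Proposition \ref{prop:height},
\[
\phi(v'-\ka(\g'_m))+O(1)\ \ge\ h_\phi(y)\ \ge\ h_\phi(x)\ \ge\ \phi(v)-\sup_n\phi(\ka(\g_n))-O(1).
\]
Hence, for a constant $C_1$ independent of $x,y,m$ and $\phi$,
\begin{equation}\label{eq:sup}
\sup_n\phi(z_n)\ge-C_1.
\end{equation}

We claim that $\dist(z_n,\cL)\le C_0+C_1+1$ for some $n$. Suppose not. Since $\cL$ is a closed convex cone, there are unit forms $\phi_k\in\cL^*$ with $\phi_k(z_k)<-C_0-C_1-1$. For $n\le k$, the element $\g_n$ is a subword of $\g_k$, so \eqref{eq:subword} gives $\phi_k(z_n)\le-C_1-1$. A subsequential limit $\phi$ of $(\phi_k)$ then satisfies $\phi(z_n)\le-C_1-1$ for all $n$. This contradicts \eqref{eq:sup}.

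Fix $n$ as in the claim. By Corollary \ref{cor:bounded}, there is $h\in\G$ with $\ka(h)=z_n+O(1)$. Put $g_m=\g'_m*h$ and $k_m=\g_n^{-1}$. By \eqref{eq:star} and \eqref{eq:back},
\[
\beta(k_m,\tau)+\ka(g_m)=-\ka(\g_n)+\ka(\g'_m)+z_n+O(1)=v'-v+O(1).
\]
By \eqref{eq:starshadow}, $(\g'_m|g_m)\ge m-O(1)$, so $g_m\to\tau'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closure}]
The heights are invariant and upper semicontinuous. So $Z(x)$ is a closed invariant set containing $x$, and the first inclusion follows.

Let $y=(\tau',v')\in Z(x)$, and take $g_m,k_m$ from Lemma \ref{lem:approach}. Let $f_m$ be the connector of $(g_m,k_m\tau)$. By the cocycle identity and \eqref{eq:starbeta},
\[
g_mf_mk_m\,x=\big(g_m*k_m\tau,\ v+\beta(k_m,\tau)+\beta(g_mf_m,k_m\tau)\big)=\big(g_m*k_m\tau,\ v'+O(1)\big).
\]
By \eqref{eq:starshadow}, the first coordinate converges to $\tau'$. Hence a subsequence converges to $y+w$ with $w=O(1)$.
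\end{proof}

\section{Dense horospheres}\label{sec:dense}

Throughout this section, $\G$ is Zariski dense.

\begin{thm}\label{thm:dense}
The orbit of $x=(\tau,v)$ is dense in $\cH$ if and only if $E(\tau)=\{0\}$.
\end{thm}

\begin{proof}
If $0\ne\phi\in E(\tau)$, then $\phi$ is bounded below on the second coordinates of the orbit. So the orbit is not dense.

Suppose that $E(\tau)=\{0\}$. Then $Z(x)=\cH$, so $Y=\overline{\G x}$ meets every fiber by Theorem \ref{thm:closure}. It suffices to show that the closed semigroup
\[
S=\{w\in V\mid Y+w\subset Y\}
\]
is all of $V$.

Let $b\in\G$ satisfy $\lambda(b)\in\inte\cL$. Choose $y\in Y$ over $b^+$, and let $Y'=\overline{\G y}\subset Y$. By \eqref{eq:jordan}, $b^ny=y+n\lambda(b)$ for all $n\in\Z$. This has two consequences. First, $Y'$ is invariant under translation by $\Z\lambda(b)$. Second, every $\phi\in E(b^+)\subset\cL^*$ vanishes at the interior point $\lambda(b)$, so $E(b^+)=\{0\}$. Therefore $Y'$ also meets every fiber, and $x+w_b\in Y'$ for some $w_b\in V$. We obtain
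\[
Y+w_b+\Z\lambda(b)\subset Y'\subset Y,
\]
that is, $w_b+\Z\lambda(b)\subset S$.

Consequently, $S$ contains a coset of the group generated by any finite collection of such vectors $\lambda(b)$. By Theorem \ref{thm:benoist}, a suitable finite collection generates a group containing a basis of $V$ with arbitrarily short vectors. So $S$ is dense, and $S=V$.
\end{proof}

\begin{cor}\label{cor:minimal}
Suppose that $r\ge2$. Every maximal proper face of $\cL^*$ equals $E(\tau)$ for some $\tau\in\La$. There are non-dense orbits in $\cH$, and there is no minimal nonempty closed invariant subset.
\end{cor}

\begin{proof}
Let $E$ be a maximal proper face and let $\phi$ be a relative interior point of $E$. Then $\phi\in\partial\cL^*$, so $\phi(u)=0$ for some nonzero $u\in\cL$. Lemma \ref{lem:exist} gives $\tau$ with $\phi\in E(\tau)$. The proper face $E(\tau)$ contains $E$, and hence equals $E$.

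The cone $\cL$ has nonempty interior and contains no line. Since $r\ge2$, it has a nonzero boundary point, and a nonzero form in $\cL^*$ vanishes there. By Lemma \ref{lem:exist} and Theorem \ref{thm:dense}, some orbit is not dense.

Suppose that $Y$ is minimal, and let $x=(\tau,v)\in Y$. Then $Y\ne\cH$, so $E(\tau)$ contains some $\phi\ne0$. Choose $w\in\cL$ with $\phi(w)>C\|\phi\|$, where $C$ is as in Theorem \ref{thm:closure}. Since $x+w\in Z(x)$, that theorem gives a point $y=x+w'\in Y$ with $\phi(w')>0$. Then $h_\phi(y)>h_\phi(x)$, so $x\notin Z(y)\supset\overline{\G y}$. This contradicts minimality.
\end{proof}

A dense orbit also lets us reduce the error in Theorem \ref{thm:closure}, at the price of a fixed translation.

\begin{thm}\label{thm:fine}
For every $\ve>0$ there is $e\in V$ such that $Z(x)+e\subset\overline{\G x}+B(0,\ve)$ for all $x\in\cH$.
\end{thm}

The proof uses the following adjustable version of the connectors.

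\begin{lem}\label{lem:tune}
Given $R,\ve>0$, there are $e\in V$ and $L>0$ with the following property. For all $g\in\G$, $\zeta\in\La$ and $w\in B(0,R)$, some $f\in\G$ satisfies
\[
(g^{-1}|f\zeta)\le L,\qquad\|\beta(gf,\zeta)-\ka(g)-e-w\|\le\ve.
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:fine}]
Apply Lemma \ref{lem:tune} with $R=R_1$. Let $y=(\tau',v')\in Z(x)$, and take $g_m,k_m$ from Lemma \ref{lem:approach}. Let $f_m$ be the element given by Lemma \ref{lem:tune} for
\[
g=g_m,\qquad\zeta=k_m\tau,\qquad w=v'-v-\beta(k_m,\tau)-\ka(g_m).
\]
The second coordinate of $g_mf_mk_mx$ is within $\ve$ of $v'+e$. By \eqref{eq:hyp}, the first coordinate converges to $\tau'$. It remains to pass to a convergent subsequence.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tune}]
Fix distinct points $\tau_1,\tau_2\in\La$, with open neighborhoods $U_1,U_2\subset\La$ whose closures are disjoint. By \eqref{eq:hyp}, there is $L$ such that every $g\in\G$ has an index $i=i(g)$ for which $(g^{-1}|\cdot)\le L$ on $U_i$. By Lemma \ref{lem:add}, $\|\beta(g,\tau_i)-\ka(g)\|\le L'$ for a constant $L'$. By Lemma \ref{lem:equi}, we can shrink the neighborhoods so that, for every $g$,
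\begin{equation}\label{eq:osc}
\|\beta(g,\cdot)-\beta(g,\tau_i)\|\le\ve/2\quad\text{on }U_i,\qquad i=i(g).
\end{equation}

Let $C_2$ bound the error in \eqref{eq:starbeta}, and put $R'=R+L'+C_2$. Choose $\tau_0$ such that the orbit of $(\tau_0,0)$ is dense; we may take $\tau_0=b^+$ with $\lambda(b)\in\inte\cL$. By compactness of $B(0,R')$, there is a finite set $F'\subset\G$ such that, for each $i\in\{1,2\}$ and $w'\in B(0,R')$, some $f'\in F'$ satisfies $f'\tau_0\in U_i$ and $\|\beta(f',\tau_0)-w'\|<\ve/4$. Since $F'$ is finite, there is a single neighborhood $U_0$ of $\tau_0$ such that these choices satisfy
\begin{equation}\label{eq:net}
f'U_0\subset U_i,\qquad\|\beta(f',\cdot)-w'\|\le\ve/2\quad\text{on }U_0.
\end{equation}
By \eqref{eq:starshadow}, an element $a$ far enough along a ray to $\tau_0$ satisfies $a*\zeta\in U_0$ for every $\zeta\in\La$. Put $e=\ka(a)$.

Now let $g,\zeta,w$ be given. Let $i=i(g)$ and let $f''$ be the connector of $(a,\zeta)$. The vector
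\[
w'=w+\big(\ka(g)-\beta(g,\tau_i)\big)+\big(e-\beta(af'',\zeta)\big)
\]
lies in $B(0,R')$. Choose $f'$ for $i$ and $w'$, and put $f=f'af''$. Then $f\zeta\in U_i$, and
\[
\beta(gf,\zeta)=\beta(g,f\zeta)+\beta(f',a*\zeta)+\beta(af'',\zeta).
\]
By \eqref{eq:osc} and \eqref{eq:net}, this is within $\ve$ of $\beta(g,\tau_i)+w'+\beta(af'',\zeta)=\ka(g)+e+w$.
\end{proof}

\section{Hausdorff dimension}\label{sec:hd}

Zariski density is not needed for the theorem of this section. We equip $\La$ with the Gromov premetric $D(\tau,\tau')=\exp(-\langle\tau|\tau'\rangle^\tb_{x_0})$ of \cite[Sec. 5]{DK}. Hausdorff measures for premetrics are defined as for metrics; see \cite[App. A]{DK}.

Let $(\g_n)$ and $(\g'_n)$ be rays to distinct points $\tau,\tau'$. It is shown in the proof of \cite[Thm. 5.7]{DK} that
\[
\langle\tau|\tau'\rangle^\tb_{x_0}=\liminf_{n\to\infty}\tfrac12\big(\ell(\g_n)+\ell(\g'_n)-\ell(\g_n^{-1}\g'_n)\big)+O(1).
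\]
Let $j=\lfloor(\tau|\tau')\rfloor$. For large $n$, the point $\g_j$ is within distance $O(1)$ of each side of a geodesic triangle with vertices $1,\g_n,\g'_n$. Applying Lemma \ref{lem:add} to the three sides, we get a constant $C_3$ with
\begin{equation}\label{eq:visual}
C_3^{-1}e^{-\ell(\g_j)}\le D(\tau,\tau')\le C_3\,e^{-\ell(\g_j)}.
\end{equation}

For a compact set $\Phi\subset\cL^*$, put
\begin{align*}
\La(\Phi)&=\{\tau\in\La\mid E(\tau)\cap\Phi\ne\emptyset\},\\
Q(\Phi)&=\{u\in\cL\mid\langle u|\tb\rangle=1,\ \phi(u)=0\text{ for some }\phi\in\Phi\}.
\end{align*}
The set $Q(\Phi)$ is compact.

\begin{thm}\label{thm:hd}
If $Q(\Phi)$ is nonempty, then $\hd\La(\Phi)=\max_{Q(\Phi)}\psi$.
\end{thm}

This contains Theorem \ref{A}(v). For the first formula there, take $\Phi=\{\phi\}$ with $\phi$ in the relative interior of $E$. Then $\La(\Phi)=\La_E$, and $\phi$ vanishes at a point of $\cL$ only if all of $E$ does. For the second, take for $\Phi$ the unit sphere of $\cL^*$ and use Theorem \ref{thm:dense}.

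\begin{proof}
\emph{Upper bound.} Let $s>a>\max_{Q(\Phi)}\psi$. For a positive integer $M$, put
\[
\G_M=\{\g\in\G\mid\phi(\ka(\g))\le M\text{ for some }\phi\in\Phi\}.
\]
As $\g\to\infty$ in $\G_M$, the vectors $\ka(\g)/\ell(\g)$ accumulate only in $Q(\Phi)$. By \eqref{eq:cover}, for large $n$ at most $e^{an}$ elements of $\G_M$ satisfy $n\le\ell(\g)<n+1$. Thus $\sum_{\g\in\G_M}e^{-s\ell(\g)}<\infty$.

Let $\mathcal O(\g)$ be the set of endpoints of rays through $\g$. By \eqref{eq:visual} and Lemma \ref{lem:add}, $\diam\mathcal O(\g)=O(e^{-\ell(\g)})$. For every $k$, the endpoints of rays contained in $\G_M$ are covered by the sets $\mathcal O(\g)$ with $\g\in\G_M$ and $|\g|=k$. Hence these endpoints form a set of zero $s$-dimensional Hausdorff measure. By Corollary \ref{cor:face}, the union of these sets over $M$ contains $\La(\Phi)$.

\emph{Lower bound.} Let $u\in Q(\Phi)$ and $W=W_u$. By Lemma \ref{lem:exist}, $\emptyset\ne\partial W\subset\La(\Phi)$. Let $s>\hd\partial W$. We will show that
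\begin{equation}\label{eq:series}
\sum_{g\in W}e^{-s\ell(g)}<\infty.
\end{equation}
This suffices. Indeed, by \eqref{eq:lower}, for large $t$ the set $W$ contains at least $\mathrm{const}\cdot t^{1-r}e^{t\psi(u)}$ elements with $\ell(g)=t+O(1)$. So \eqref{eq:series} implies $\psi(u)\le s$.

Given $\eta>0$, cover $\partial W$ by nonempty sets $A_i$ with $\diam A_i\le\rho_i$, where $\rho_i>0$ and $\sum\rho_i^s<\eta$. Choose $\tau_i\in A_i$ and a ray to $\tau_i$. Let $p_i$ be the first vertex of this ray with $e^{-\ell(p_i)}\le C_3\rho_i$. By \eqref{eq:visual}, every $\tau\in A_i$ satisfies $(\tau_i|\tau)\ge|p_i|$. Hence $\tau$ has a neighborhood in $\G\cup\La$ whose group elements $g$ satisfy
\[
|g|\ge|p_i|,\qquad(g|\tau_i)\ge|p_i|-\delta.
\]
For such $g$, a geodesic from $1$ to $g$ passes within a uniform distance $C_4$ of $p_i$. Let $P\subset\G$ be the $C_4$-neighborhood of the set of all $p_i$. Then $\sum_{p\in P}e^{-s\ell(p)}\le C_5\eta$, where $C_5$ does not depend on $\eta$.

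The neighborhoods just described cover $\partial W$. So they contain all of $W$ outside a finite set $W_0$. Every $g\in W\setminus W_0$ can therefore be written as $g=pg'$, with $p\in P$ and $|g|=|p|+|g'|$. The subword $g'$ belongs to $W$, and $\ell(g)=\ell(p)+\ell(g')+O(1)$. Consequently, the finite sums $\Sigma_n=\sum_{g\in W,\,|g|\le n}e^{-s\ell(g)}$ satisfy
\[
\Sigma_n\le\card W_0+C_6\,\eta\,\Sigma_n,
\]
with $C_6$ independent of $\eta$ and $n$. Taking $\eta<1/(2C_6)$ bounds $\Sigma_n$ independently of $n$, which proves \eqref{eq:series}.
\end{proof}

\section{Examples}

\subsection{Product of two hyperbolic planes}

Let $\rho_1,\rho_2$ represent distinct points of the Teichm\"uller space of a closed surface, and let $\G<\mathrm{PSL}(2,\R)^2$ be the image of $\rho_1\times\rho_2$. This is a Zariski dense $\smod$-Anosov subgroup; compare \cite[Subsec. 10.1]{DK}. Here $\ka(\g)=(d_1(\g),d_2(\g))$ records the displacements in the two factors, and
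\[
\cL=\{(v_1,v_2)\mid m_-v_1\le v_2\le m_+v_1\},
\]
where $m_-<m_+$ are the infimum and the supremum of the ratios of translation lengths.

A point of $\cH$ is a pair of horocycles whose base points correspond under the boundary map. The cone $\cL^*$ has three proper faces, and all of them occur. By Theorem \ref{thm:dense} and Corollary \ref{cor:face}, an orbit is dense exactly when both
\[
m_+d_1(\g_n)-d_2(\g_n)\qquad\text{and}\qquad d_2(\g_n)-m_-d_1(\g_n)
\]
are unbounded along a ray to its base point. No closed geodesic is required to realize $m_\pm$. Canary--Kim \cite[Cor. 1.2]{CaK} proved that $\psi$ vanishes on $\partial\cL$ for these groups. So the base points of non-dense orbits form a nonempty set of Hausdorff dimension zero.

\subsection{Decorated flags in $\R^d$}

Let $\G<\mathrm{SL}(d,\R)$ be Zariski dense and $\smod$-Anosov, for instance a Zariski dense Hitchin group. By \eqref{eq:linear}, a point of $\cH$ is a limit flag together with a volume element $\pm w_k\in\wedge^k\R^d$ on its $k$-dimensional subspace, for each $1\le k<d$. Theorem \ref{thm:dense} says that its orbit is dense unless there is a nonzero $(a_1,\dots,a_{d-1})\in\R^{d-1}$ such that
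\[
\inf_{\g\in\G}\ \prod_{k=1}^{d-1}\|\g w_k\|^{a_k}>0.
\]
For $d\ge3$, such flags always exist by Corollary \ref{cor:minimal}. Thus the minimality asserted in \cite{CG} holds for no Zariski dense $\smod$-Anosov subgroup of $\mathrm{SL}(d,\R)$ when $d\ge3$.

\subsection{Proper actions on homogeneous spaces}

Let $\tmod=\smod$, so that $\ka$ is the Cartan projection. Let $H<G$ be a reductive subgroup. The set $\ka(H)$ is at finite Hausdorff distance from a closed cone $\mathfrak c\subset\Delta$. By the criterion of Benoist \cite{B96} and Kobayashi \cite{Ko}, $\G$ acts properly on $G/H$ if and only if $\dist(\ka(\g),\mathfrak c)\to\infty$ as $\g\to\infty$. Following Kassel--Kobayashi \cite{KK}, the action is \emph{sharp} if this distance is at least $c\|\ka(\g)\|-C$ for some $c,C>0$. Kassel--Tholozan \cite{KT} proved that proper cocompact actions are sharp. For $\smod$-Anosov subgroups, cocompactness is unnecessary.

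\begin{cor}\label{cor:sharp}
For a nonelementary $\smod$-Anosov subgroup $\G$, the following are equivalent:
\begin{enumerate}[(i)]
\setlength\itemsep{0em}
\item the action of $\G$ on $G/H$ is proper,
\item $\cL\cap\mathfrak c=\{0\}$,
\item the action of $\G$ on $G/H$ is sharp.
\end{enumerate}
\end{cor}

\begin{proof}
If $\cL\cap\mathfrak c$ contains a ray, then by Corollary \ref{cor:bounded} infinitely many vectors $\ka(\g)$ lie within distance $R_0$ of $\mathfrak c$. So (i) implies (ii). If (ii) holds, then $\dist(v,\mathfrak c)\ge c\|v\|$ on $\cL$ for some $c>0$, and Corollary \ref{cor:bounded} gives (iii). Finally, (iii) implies (i) by the properness criterion.
\end{proof}

\end{document}
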